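\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}

\title{Evasive sets, caps, and collinear triples over large prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{cap} in $\F_p^d$ is a set with no three collinear points. A cap has $O(p^{d-1})$ elements, and Ihringer and Verstra\"ete conjectured that this exponent can be lowered by a positive constant. We prove that over prime fields it can be lowered by any constant, once the dimension is large enough. That is, for every $m$ there is $d_0$ such that for all $d\geq d_0$ and all odd primes $p$, every cap in $\F_p^d$ has at most $p^{d-m}$ elements.

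The same bound holds for the length of a linear code of distance four and redundancy $d$. It also holds for $(k,3^k-1)$-subspace evasive sets, with $d_0$ depending on $k$, which passes the barrier $2^k$ in the work of Sudakov and Tomon.
\end{abstract}

\section{Introduction}

A subset of $\F_q^d$ is \emph{$(k,c)$-subspace evasive} if it meets each affine subspace of dimension $k$ in at most $c$ points. Such a set has at most $cq^{d-k}$ elements. Dvir and Lovett \cite{DL} showed that this order of magnitude is attained when $c$ is large in terms of $d$ and $k$, and Sudakov and Tomon \cite{ST} gave another proof and several geometric applications. Here we ask what happens when $c$ is small and the field is large.

\subsection{Caps and coding theory}

The first case is that of $(1,2)$-subspace evasive sets, known as \emph{caps}. Finding their maximum size is one of the oldest problems of finite geometry, see \cite{HT}. The trivial bound $O(q^{d-1})$ is sharp for $d\leq 3$, and products of quadrics give caps of size $q^{\lfloor 2d/3\rfloor}$. The Fourier analytic method \cite{M,BE} improves the trivial bound over $\F_p$ by a factor of order $d$. Following Croot, Lev and Pach \cite{CLP}, Ellenberg and Gijswijt \cite{EG} proved that for each odd prime $p$ there is $c_p<1$ such that caps in $\F_p^d$ have size $O((c_pp)^d)$. However, $c_p$ is bounded away from $0$, so this beats the trivial bound only if $d=\Omega(\log p)$.

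To our knowledge, every published upper bound for fixed $d$ and large primes $p$ has order $p^{d-1}$. Ihringer and Verstra\"ete \cite[Conjecture 6.1]{IV} conjectured a bound $O(q^{d-1-\eps})$ with some $\eps>0$, where necessarily $d\geq4$. We prove much more for prime fields and large dimension.

\begin{theorem}\label{thm:cap}
For every $m$ there exists $d_0=d_0(m)$ such that for every $d\geq d_0$ and every odd prime $p$, a cap in $\F_p^d$ has at most $p^{d-m}$ elements.
\end{theorem}

Representatives of the points of a cap in $PG(d-1,p)$ form a cap in $\F_p^d$, so the theorem covers projective caps. Equivalently, a linear code over $\F_p$ with minimum distance $4$ and redundancy $d\geq d_0(m)$ has length at most $p^{d-m}$. Thus the Hamming bound is off by an unbounded power of the alphabet size. A cap in $\F_{p^h}^d$ is a cap in $\F_p^{hd}$, so the result extends to $q=p^h$ with $h$ fixed. Our proof gives no explicit $d_0$. It leaves the conjecture open in small dimension, and for fields in which both $p$ and $h$ are unbounded.

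\subsection{Evasive sets beyond the box theorem}

Extending work of Ben-Aroya and Shinkar, Sudakov and Tomon \cite{ST} used the Erd\H{o}s box theorem to bound the size of $(k,c)$-subspace evasive sets. They noted that $c=2^k$ is a barrier for any argument which ignores the field. We pass it for all odd primes simultaneously.

\begin{theorem}\label{thm:evasive}
For all $k$ and $m$, if $d$ is sufficiently large and $p$ is any odd prime, then every $(k,3^k-1)$-subspace evasive set in $\F_p^d$ has at most $p^{d-m}$ elements.
\end{theorem}

To deduce this, let $S$ have density more than $p^{-m}$, and write $\F_p^d=\F_p^{d_1}\times\F_p^{d-d_1}$ with $d_1=d_0(m+1)$. At least a proportion $p^{-m-1}$ of the fibres of $S$ over the second factor have density more than $p^{-m-1}$, and so contain a collinear triple. The same triple occurs in more than a proportion $p^{-m-1-3d_1}$ of all fibres. By induction on $k$, the set $S$ contains a product of $k$ collinear triples, which has $3^k$ points and lies in a $k$-dimensional affine subspace.

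\subsection{Collinear triples with a prescribed ratio}

We derive Theorem \ref{thm:cap} from a stronger statement about the equation
\begin{equation}\label{eq:main}
x+\lambda y=(1+\lambda)z,\qquad \lambda\in\F_p\setminus\{0,-1\}.
\end{equation}

\begin{theorem}\label{thm:main}
For all $m\geq1$ and $\gamma>0$, the following holds if both $d$ and the prime $p$ are sufficiently large. Let $A\subset\F_p^d$ with $|A|\geq p^{d-m}$. Then for all but at most $p^\gamma$ values of $\lambda$, equation \eqref{eq:main} has a solution in distinct points of $A$.
\end{theorem}

Theorem \ref{thm:cap} follows by taking $\gamma=1/2$ and applying \cite{EG} to the finitely many remaining primes. Exceptional ratios are unavoidable. As in Behrend's construction \cite{B}, a popular sphere in $[L]^d$ with $L=\lfloor p^{1-1/d}/4\rfloor$ has at least $p^{d-3}$ points for large $p$, and it avoids every ratio $1\leq\lambda\leq p^{1/d}$.

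The proof has three parts. In Section \ref{sect:window}, we pass to a weighted piece of $A$ whose density cannot be increased by a power of $p$. The weight is a substitute for a Bohr set, and we find it by a form of the sifting argument of Kelley and Meka \cite{KM}, itself related to almost-periodicity \cite{CS}. In Section \ref{sect:generic}, we show by the polynomial method that generic dilates of its spectrum satisfy no additive relation. In Section \ref{sect:spectrum}, we prove that there are at most $\eta^{-3}p^{o(1)}$ essentially different Fourier coefficients of size $\eta$, and that equality forces $\eta=p^{-o(1)}$. This critical case is the one met by Bateman and Katz \cite{BK} and by Bloom and Sisask \cite{BS}. In place of their structure theorem we use an entropy argument, inspired by the theory of random walks on groups \cite{KV}. Section \ref{sect:count} combines the three parts.

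\section{Preliminaries}\label{sect:prelim}

From now on, suppose that Theorem \ref{thm:main} fails for some $m$ and $\gamma$. Then for every $n$ there are a space $G=\F_p^d$ with $p,d\geq n$, a set $A\subset G$ of density at least $p^{-m}$, and a set $\Lambda$ of more than $p^\gamma$ ratios for which \eqref{eq:main} has only the solutions $x=y=z$ in $A$.

\subsection{Asymptotic notation}

All further objects may depend on $n$ and on a second parameter $\eps\in\{1,\frac12,\frac13,\dots\}$. Limits are taken along fixed non-principal ultrafilters, \emph{first} as $n\to\infty$ and \emph{then} as $\eps\to0$. By $o(1)$ we denote a quantity whose iterated limit is $0$. A number is \emph{constant} if it depends on neither parameter, and \emph{moderate} if it is $O_\eps(1)$, that is, bounded in $n$ for each $\eps$. A set is \emph{small} if it has $p^{O_\eps(1)}$ elements.

We write $X\lesssim Y$ for $X\leq p^{o(1)}Y$, and $X\approx Y$ if also $Y\lesssim X$. A subset is \emph{dense} if its proportion is $\gtrsim1$. As $(\log p)^{O_\eps(1)}\lesssim1$, dyadic pigeonholing costs nothing. We use two standard principles throughout.
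\begin{itemize}
\item[(D)] If a construction works with error $\delta$ for every constant $\delta>0$, then it works with error $o(1)$. To see this, let $\delta$ tend to $0$ slowly enough with $\eps$. Moderate quantities stay moderate.
\item[(U)] If a statement holds for every choice of some object, then its $o(1)$ terms and moderate bounds can be taken uniform in that choice. For the former, apply it to the worst choice. For the latter, fix $\eps$ and the error. If no bound $K$ served all choices, then letting $K$ grow slowly with $n$ would give a choice served by no bound.
\end{itemize}

We use averages on $G$ and sums on the dual space $\wh G$, whose characters are denoted by $e_\xi$. The \emph{spectrum} of $f$ is the support of $\wh f$, and $\check v=\sum v(\xi)e_\xi$. A \emph{density} is a nonnegative function on $G$ with mean at most $1$ and maximum $p^{O_\eps(1)}$.

Let $m_0\in[0,m]$ be the infimum of $-\lim_n\log_p\langle1_A,\alpha*\beta\rangle$ over all sequences of pairs of densities bounded by a fixed power of $p$. Set $a=p^{m_0}1_A$. Then $a\leq p^m$ and
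\begin{equation}\label{eq:spread}
\langle a,\alpha*\beta\rangle\lesssim1\quad\text{for all densities }\alpha,\beta,
\end{equation}
while $\langle a,\alpha*\beta\rangle\geq p^{-\eps}$ for some pair of densities.

\subsection{Tame sets}

A \emph{weight} is a nonnegative function $v$ on $\wh G$ with small support and $\|v\|_2=1$. Write $C_v(\xi)=\sum_xv(x)v(x+\xi)\leq1$. A set $P\subset\wh G$ is \emph{tame} if $C_v\gtrsim1$ on $P$ for some weight $v$. If $v,v',v_0$ are weights, then so is $v\star v_0=\sqrt{v^2*v_0^2}$, and Cauchy--Schwarz gives
\begin{equation}\label{eq:star}
\sum_x(v\star v_0)(x)\,(v'\star v_0)(x+\xi+\pi)\geq C_{v_0}(\pi)\sum_xv(x)v'(x+\xi).
\end{equation}
Hence dilates, sums and unions of a constant number of tame sets are tame. Every set $P$ of size $\lesssim1$ is tame, by taking $v$ uniform on $P\cup\{0\}$.

\begin{lemma}\label{lem:tame}
(i) If $\omega$ is a density and $|\wh\omega|\gtrsim1$ on $P$, then $P$ is tame.

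(ii) If $g$ has tame spectrum, then $\langle a,|g|^2\rangle\lesssim\|g\|_2^2$.
\end{lemma}

\begin{proof}
(i) Let $\omega\leq p^K$ with $K\geq1$, and let $|\wh\omega|\geq\rho\approx1$ on $P$. By Parseval, $P$ is small. Let $\mu$ be the uniform distribution on a subset $P'\subset P$, and choose unimodular $c_\xi$ such that $g=\sum\mu(\xi)c_\xi e_\xi$ satisfies $\langle\omega,g\rangle\geq\rho$. For $k=\lceil K/\eps\rceil$, we have
$\|\mu^{*k}\|_2^2\geq\E|g|^{2k}\geq p^{-K}\rho^{2k}$.
So $\|\mu^{*(j+1)}\|_2\gtrsim\|\mu^{*j}\|_2$ for some $j<k$. If $v,v'$ are the normalizations of $\mu^{*j}$ and $\mu^{*(j+1)}$, then the normalization of $v+v'$ works for a dense subset of $P'$. Repeating this, we cover $P$ using $\lesssim1$ weights, and their normalized sum works for $P$.

(ii) Let $v$ be a weight for the spectrum of $g$ and $\omega=|\check v|^2$, so that $\wh\omega=C_v$. Then $g=g'*\omega$, where $g'$ has small spectrum and $\|g'\|_2\lesssim\|g\|_2$. As $|g|^2\leq|g'|^2*\omega$, we are done by \eqref{eq:spread}.
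\end{proof}

A set is \emph{$P$-separated} if it has $\lesssim1$ points in every translate of $P$.

\begin{lemma}\label{lem:group}
(i) Let $P\neq\emptyset$ be small. Every small family of points of $\wh G$ has a dense subfamily which splits into groups of a common size $t$, each inside a translate of $P$, such that every translate of $P$ contains at most $2t$ members of the subfamily. One can pick a member from each group so as to get a $P$-separated set.

(ii) Let $v,v'$ be weights and $w$ be random with $\E\sum_xv(x)v'(x+w)\gtrsim1$. Then $\E|Q\cap(Q-w)|\gtrsim|Q|$ for some nonempty $Q\subset\operatorname{supp}v\cup\operatorname{supp}v'$.
\end{lemma}

\begin{proof}
(i) Repeatedly remove a largest possible group, keep the groups whose sizes lie in a popular range $[t,2t)$, and trim them. Random representatives work by Chernoff's bound.

(ii) Some dyadic level sets $Q_1,Q_2$ of $v,v'$ satisfy $\E|Q_1\cap(Q_2-w)|\gtrsim\sqrt{|Q_1||Q_2|}$. Then $|Q_1|\approx|Q_2|$, and we take their union.
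\end{proof}

Logarithms and entropies are to base $p$, and random variables have small support. A \emph{$P$-rounding} of a random $S\in\wh G$ is a function $c$ of $S$ with $S-c\in P$. The next lemma is a standard sampling argument, compare \cite{HJMR}.

\begin{lemma}\label{lem:round}
If $S-Y\in P$ always, then $S$ has a $P$-rounding $c$ with $H(c)\leq I(S;Y)+o(1)$.
\end{lemma}

\begin{proof}
Take independent samples $Y_1,Y_2,\dots$ from the law of $Y$, and let $T$ be the first index with $S-Y_T\in P$. Given $S=s$, its mean is $1/\Pr(Y\in s-P)$, so $\E\log T\leq I(S;Y)$. Fix samples for which this still holds and put $c=Y_T$. Comparing with the law proportional to $t^{-1-1/\ln p}$ gives $H(T)\leq\E\log T+o(1)$.
\end{proof}

\section{Finding a window}\label{sect:window}

A \emph{window} is a function $\psi$ with $\|\psi\|_2=1$ and tame spectrum. In this section, we show that a convolution of two densities can be replaced by $|\psi|^2$ for a window $\psi$. Throughout, $F:G\to[0,1]$ and $\kappa\geq p^{-O(1)}$.

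\begin{lemma}\label{lem:sift}
If $\langle F,\alpha*\beta\rangle\geq\kappa$ for densities $\alpha,\beta$, then there are densities $\tau_0,\tau_1,\dots$ such that for every moderate $L$, some translate of $\tau_0*\dots*\tau_L$ has inner product at least $p^{-\eps}\kappa$ with $F$.
\end{lemma}

\begin{proof}
Let $\beta\leq p^K$, let $k$ be moderate, and put $\phi(y)=\E_x\alpha(x)F(x+y)$. Then $\|\phi\|_k\geq p^{-K/k}\kappa$. For $s\in G^k$, define
$$\tau_s(t)=\prod_j\alpha(s_j-t),\qquad\beta_s(y)=\prod_jF(s_j+y).$$
We have $\E_s\tau_s(t)\beta_s(y)=\phi(t+y)^k$. Therefore $\E_s\|\tau_s\|_1\|\beta_s\|_1=\E\phi^k$ and $\E_s\langle\phi,\tau_s*\beta_s\rangle=\E\phi^{k+1}\geq\|\phi\|_k\E\phi^k$. Hence some $s$ satisfies
$$\langle\phi,\tau_s*\beta_s\rangle\geq\tfrac12p^{-K/k}\kappa\big(\|\tau_s\|_1\|\beta_s\|_1+\E\phi^k\big).$$
Normalizing, we get densities $\tau,\beta'$ with $\langle F,\alpha*\tau*\beta'\rangle\geq\frac12p^{-K/k}\kappa$. Repeat with $\alpha*\tau$ and $\beta'$, choosing $k$ so that step $l$ loses at most $p^{\eps2^{-l}}$. After $L$ steps, replace the last factor by the best translation.
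\end{proof}

\begin{lemma}\label{lem:square}
Let $\alpha,\tau_1,\dots,\tau_J$ be densities, where $\alpha\leq p^K$, $J$ is moderate and $(K+1)/J=o(1)$. Suppose that $\langle F,\alpha*\tau_1*\dots*\tau_J\rangle\geq\kappa$. Then there are $j$ and $\psi$ such that $\|\psi\|_2=1$, $\langle F,|\psi|^2\rangle\gtrsim\kappa$, and $|\wh\tau_j|^2\gtrsim\kappa$ on the spectrum of $\psi$.
\end{lemma}

\begin{proof}
Let $\nu_0$ be the restriction of $\alpha$ to one of its dyadic level sets, and let $\nu_j$ be the restriction of $\nu_{j-1}*\tau_j$ to one of its dyadic level sets. Choose these so that $\langle F,\nu_j*\tau_{j+1}*\dots*\tau_J\rangle\gtrsim\kappa$ for all $j$, and let $L_j$ be the level of $\nu_j$. As $L_0\leq p^K$ and $L_J\gtrsim\kappa$, some $j$ has $L_j\gtrsim L_{j-1}$. A translate of $\nu_j$ has inner product $\gtrsim\kappa$ with $F$, and $\|\nu_{j-1}\|_2^2\leq2L_{j-1}$. So the corresponding translate $\psi_0$ of $(\nu_{j-1}/\|\nu_{j-1}\|_2)*\tau_j$ satisfies $\kappa':=\langle F,\psi_0^2\rangle\gtrsim\kappa$. Deleting the frequencies with $|\wh\tau_j|^2<\kappa'/4$ changes $\psi_0$ by at most $\sqrt{\kappa'}/2$ in $L^2$. The result has norm at most $1$, and we normalize it.
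\end{proof}

\begin{corollary}\label{cor:window}
If $\langle F,\alpha*\beta\rangle\gtrsim1$ for densities $\alpha,\beta$, then $\langle F,|\psi|^2\rangle\gtrsim1$ for some window $\psi$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:sift}, and then Lemma \ref{lem:square} to $\tau_0$ and the convolutions of blocks of $1/\eps$ further factors. By the AM--GM inequality, the average of $|\wh\tau_l|^2$ over the selected block is $\gtrsim1$ on the spectrum of $\psi$. This spectrum is tame by Lemma \ref{lem:tame}.
\end{proof}

For the set $A$ itself, we need more control.

\begin{lemma}\label{lem:setup}
After translating $A$ and replacing $G$ by a subspace of moderate codimension, there is a window $\psi$ with $\langle a,|\psi|^2\rangle\gtrsim1$, whose spectrum lies in a symmetric tame set $P\ni0$. Moreover, there are densities $\omega_1,\omega_2$ with nonnegative Fourier transforms, and moderate $K\geq1$ and $J\geq K/\eps$, such that
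\begin{itemize}
\item[(a)] $\omega_1\leq p^K$, and $\wh\omega_1\wh\omega_2^{\,J}\geq p^{-O(\eps)}$ on $P$;
\item[(b)] $\sum_{\xi\in W}\wh\omega_2(\xi)\lesssim1$ for every affine subspace $W\subset\wh G$ of moderate dimension.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\eps$ and $L$. By Lemma \ref{lem:sift} and averaging over level sets, there are sets $T_0,\dots,T_L$ such that a random sum of their elements is in $A$ with probability at least $p^{-m_0-3\eps}$. Here $T_l$ has density at least $p^{-K_l}$, where $K_l\geq1$ does not depend on $L$. Put $\delta_l=2^{-l}\eps/K_l$.

Consider all choices of a subspace $G'$ of bounded codimension and of nonempty sets $T_l$, each inside a coset of $G'$. If $N$ tuples of $T_0\times\dots\times T_L$ have their sum in $A$, the \emph{value} of the choice is
$$N\Big/\prod_l|T_l|^{1-\delta_l}|G'|^{\delta_l}\leq1.$$
Take a choice whose limiting exponent is within $\eps\min_l\delta_l/2$ of the supremum. Its value is at least $p^{-m_0-6\eps}$. Hence $|T_l|/|G'|\geq p^{-K_l'}$ with $K'_l=(m+6)/\delta_l$.

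Fix $D$. For each $l$, repeatedly delete what is left of $T_l$ in a coset of a subspace $V\leq G'$ of codimension at most $D$, whenever this piece has density at least $p^\eps|T_l|/|G'|$ in the coset. We claim that half of the $N$ tuples survive. Otherwise, a piece $T$ deleted from some $T_l$ is used by at least $N|T|/((2L+2)|T_l|)$ tuples. Replace $T_l$ by $T$ and $G'$ by $V$, and replace the other sets, one at a time, by their best intersections with cosets of $V$. The change in coordinate $l$ multiplies the value by $\Omega(p^{\eps\delta_l})$. By H\"older's inequality, the other changes do not decrease it. This is a contradiction.

Let $D$ grow slowly with $n$. Let $\tau_l$ be $|G'|/|T_l|$ times the indicator of what is left of $T_l$, translated into $G'$. Then $\tau_l\leq p^{K_l'}$ and, for a translate of $A$, we have $\langle a,\tau_0*\dots*\tau_L\rangle\gtrsim1$. Also, $\tau_l$ has average at most $p^\eps$ on every coset of bounded codimension. Thus $\sum_W|\wh\tau_l|^2\leq p^\eps$ for linear subspaces $W$ of bounded dimension, and for their cosets by positivity.

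Now we choose $L$. Let $J_0=\lceil K'_0/\eps\rceil$, and distribute $\tau_1,\dots,\tau_{J_0/\eps}$ equally among $J_0$ blocks. Let $K$ be the largest $K_l'$ among them and $J=\lceil K/\eps\rceil$. Add $J/\eps$ further factors to each block. Apply Lemma \ref{lem:square} to $\tau_0$ and the convolutions of the blocks. Let $P$ be the set on which the product of $|\wh\tau_l|^2$ over the selected block is at least $p^{-m-1}$. Let $\wh\omega_1$ and $\wh\omega_2$ be the averages of $|\wh\tau_l|^2$ over the first and the second part of this block. Then (a) follows from the AM--GM inequality, (b) was shown above, and $P$ is tame by Lemma \ref{lem:tame}.
\end{proof}

From now on, $G$ denotes this subspace. Note that \eqref{eq:spread} remains true, and that $|G|$ still exceeds every moderate power of $p$.

\section{Generic dilates}\label{sect:generic}

In this section, $P$ is the set given by Lemma \ref{lem:setup}. We start with an interpolation lemma, which is the only place where we need the field to be prime. Its use of a stabilizer is borrowed from zero estimates on algebraic groups \cite{P}.

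\begin{lemma}\label{lem:interp}
Let $s$ be constant, let $\Phi$ be an injective additive map from $\wh G^s$ to a finite-dimensional space over a field $\mathbb K\supset\F_p$, and let $Q\subset\wh G^s$ be tame. Suppose that every affine subspace of moderate dimension over $\mathbb K$ contains $\lesssim1$ points of $\Phi(Q)$. Then every function $\Phi(Q)\to\mathbb K$ is given by a polynomial of degree $\lesssim1$.
\end{lemma}

\begin{proof}
Identify points with their images, and let $D=\lfloor p^{\eps/2}\rfloor$. Let $Z(X)$ be the common zero set of the polynomials of degree at most $D$ vanishing on $X$. Apply Lemma \ref{lem:group}(ii) and pass to a bipartite subgraph of large minimum degree. This gives $\rho\approx1$ with the following property. For every nonempty $S\subset Q$, there are nonempty small sets $Q_1,Q_2$ such that each $x\in Q_1$ has $x+\sigma\in Q_2$ for at least $\rho|S|$ elements $\sigma\in S$, and each $x\in Q_2$ has $x-\sigma\in Q_1$ for at least $\rho|S|$ of them.

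Call $S$ \emph{robust} if $S\subset Z(S')$ for every $S'\subset S$ with $|S'|\geq\rho|S|$. In this case $Q_1+S\subset Z(Q_2)$, and so $Z(Q_1)+S\subset Z(Q_2)$. Likewise, $Z(Q_2)-S\subset Z(Q_1)$. Thus $Z(Q_1)$ is invariant under $S-S$. If $S-S$ has $e$ elements that are independent over $\mathbb K$, then $Z(Q_1)$ contains a translate of their $\F_p$-span. As $D<p$, this forces $|Q_1|\geq\binom{D+e}{e}$. So $e$ is moderate, and robust sets have size at most some $L\lesssim1$.

We show by induction that functions on $S\subset Q$ can be interpolated in degree $L+D\rho^{-1}\ln|S|$. This is clear if $|S|\leq L$. Otherwise, some $g$ of degree at most $D$ has a zero set $S_0\neq S$ in $S$ with $|S_0|\geq\rho|S|$. Interpolate on $S_0$, and then correct the values on $S\setminus S_0$ by a multiple of $g$. Since $\ln|S\setminus S_0|\leq\ln|S|-\rho$, the degree is as claimed.
\end{proof}

Let $\Omega=\omega_1*\omega_2^{*J}$, and define the tame sets
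$$\Sigma=\{\wh\Omega\geq p^{-\eps^{1/2}}\},\qquad\Sigma'=\{\wh\Omega\geq p^{-\eps^{1/3}}\}.$$
Then $P\subset\Sigma\subset\Sigma'$. By Cauchy--Schwarz, $\sum_{w,w'\in X}\wh\Omega(w-w')\geq(\sum_{w\in X}\wh\Omega(w))^2$ for every $X$, and the same holds for tensor powers of $\Omega$. Hence, for constant $s$,
\begin{equation}\label{eq:pairs}
\begin{array}{l}
t\text{ points of }P\text{ form }\gtrsim t^2\text{ pairs with difference in }\Sigma,\\
t\text{ points of }\Sigma^s\text{ form }\gtrsim t^2\text{ pairs with difference in }(\Sigma')^s,
\end{array}
\end{equation}
where pairs are ordered and equal points are allowed.

A random $\boldsymbol\lambda\in\F_p^k$ is \emph{unpredictable} if, for a constant $c>0$, each coordinate takes each value with probability at most $p^{-c}$ given the earlier coordinates. We will treat the ratios as indeterminates; a related device is used in \cite{L}.

\begin{lemma}\label{lem:generic}
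Let $r_1,\dots,r_s\in\F_p(t_1,\dots,t_k)$ be linearly independent over $\F_p$, with $s,k$ and the degrees constant. Let $w_0\in\wh G^s$, and let $\boldsymbol\lambda$ be unpredictable and avoid the poles. Then for some value of $\boldsymbol\lambda$, no nonzero $w\in w_0+(\Sigma')^s$ satisfies $\sum_jr_j(\boldsymbol\lambda)w^{(j)}=0$.
\end{lemma}

\begin{proof}
Suppose that there is always such a $w=w(\boldsymbol\lambda)$. Clearing denominators, we may assume that the $r_j$ are polynomials. The function $F=|\E_{\boldsymbol\lambda}e_w|^2$ on $G^s$ satisfies $\langle F,\Omega^{\otimes s}\rangle\gtrsim1$. By Lemma \ref{lem:square}, we have $\langle F,|\psi'|^2\rangle\gtrsim1$ for a unit vector $\psi'$ with $\wh\omega_2^{\otimes s}\gtrsim1$ on its spectrum. Writing $v=|\wh{\psi'}|$ and expanding $F$, we find $w'$ with $\E_{\boldsymbol\lambda}\sum_xv(x)v(x+w-w')\gtrsim1$. Lemma \ref{lem:group}(ii) gives a set $Q$, inside two translates of this spectrum, with
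$$\E_{\boldsymbol\lambda}|Q\cap(Q-w)|\gtrsim|Q|.$$
The set $Q$ is tame. By Lemma \ref{lem:setup}(b), it has $\lesssim1$ points in every affine subspace of moderate dimension.

Let $\mathbb K=\F_p(t_1,\dots,t_k)$, and let $\Phi(x)=\sum r_jx^{(j)}\in\mathbb K\otimes\wh G$, which is injective. Polynomial vectors with independent leading coefficients are independent over $\mathbb K$, and only a constant number of monomials occur. So the preimage of a subspace of dimension $e$ has dimension $O(e)$ over $\F_p$. Therefore Lemma \ref{lem:interp} applies. It gives $|Q|$ monomials of degree $\lesssim1$ whose evaluation matrix on $\Phi(Q)$ is nonsingular. The determinant is a nonzero polynomial $\mathcal D$ in $t_1,\dots,t_k$ of degree $\lesssim|Q|$.

At $\boldsymbol\lambda$, the rows of $x$ and $x+w$ coincide. So $\mathcal D$ vanishes there with multiplicity at least $|Q\cap(Q-w)|/2$. On the other hand, the expected multiplicity is at most $p^{-c}\deg\mathcal D$, by the induction of \cite{DKSS}, which we recall. Let $\mathcal D$ have degree $e$ in $t_k$ and leading coefficient $\mathcal D_e$, and suppose that $\mathcal D_e$ has multiplicity $\mu$ at $\boldsymbol\lambda'=(\lambda_1,\dots,\lambda_{k-1})$. Then some Hasse derivative of $\mathcal D$ of order $\mu$ restricts at $\boldsymbol\lambda'$ to a polynomial of degree $e$ in $t_k$. So the conditional expectation of the multiplicity of $\mathcal D$ is at most $\mu+p^{-c}e$. We conclude that $|Q|\lesssim p^{-c}|Q|$, a contradiction.
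\end{proof}

Let $(r,r')$ be either $(\frac1t,\frac1{1+t})$ or $(t,\frac t{1+t})$. Call $(\lambda_1,\dots,\lambda_k)$ \emph{generic} if the map
$$(\sigma_0,\sigma_1,\sigma_1',\dots,\sigma_k,\sigma_k')\mapsto\sigma_0+\sum_j\big(r(\lambda_j)\sigma_j+r'(\lambda_j)\sigma_j'\big)$$
has no nontrivial zero in $(\Sigma')^{2k+1}$. By \eqref{eq:pairs}, its fibres in $\Sigma^{2k+1}$ then have size $\lesssim1$. For $k=1$, the two choices of $(r,r')$ give the same notion.

\begin{corollary}\label{cor:generic}
Let $I\subset\Lambda$ be dense, and let $0\leq u<k$ be constants. All but a proportion $2^k|I|^{-(u+1)/2}$ of the tuples in $I^k$ become generic after deleting at most $u$ entries.
\end{corollary}

\begin{proof}
View the exceptional tuples as the leaves of a tree of prefixes. Working from the last level to the first, split them into at most $2^k$ trees, so that on each level of each tree either all nodes or no nodes have at least $|I|^{1/2}$ children. If a tree has at least $k-u$ levels of the first kind, then a random descent gives an unpredictable tuple on these coordinates which is never generic. This contradicts Lemma \ref{lem:generic}. So each tree has at most $|I|^{k-(u+1)/2}$ leaves.
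\end{proof}

\section{The large spectrum}\label{sect:spectrum}

In this section, $\psi$ is an arbitrary window, $P\ni0$ is a symmetric tame set containing its spectrum, and $f=a|\psi|^2$. By Lemma \ref{lem:tame}, $\E f\lesssim1$. Let $\eta\geq p^{-O_\eps(1)}$ and $y=\log(1/\eta)$. An \emph{$\eta$-system} is a nonempty $P$-separated set $\Delta$ on which $|\wh f|\gtrsim\eta$. It is \emph{critical} if $\eta^3|\Delta|\gtrsim1$. Our goal is the following.

\begin{theorem}\label{thm:spectrum}
Every $\eta$-system satisfies $\eta^3|\Delta|\lesssim1$. If it is critical, then $\eta\approx1$.
\end{theorem}

By separation and Cauchy--Schwarz,
\begin{equation}\label{eq:orth}
\Big\|\psi\sum_{\xi\in\Delta}c_\xi e_\xi\Big\|_2^2\lesssim\sum|c_\xi|^2.
\end{equation}
For a random sequence $\xi_1,\xi_2,\dots$ in $\Delta$, write $S_j=\xi_1+\dots+\xi_j$ and $h(j)=H(\xi_1,\dots,\xi_j)-2yj$.

\subsection{Three inequalities}

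\begin{lemma}\label{lem:walk}
We have $\eta^2|\Delta|\lesssim p^m$. If $j$ is constant and $c$ is a random variable such that $S_j-c$ lies in a tame set, then $h(j)\leq H(c)/2+o(1)$.
\end{lemma}

\begin{proof}
Let $g=a\psi$. As $f=g\overline\psi$, we have $\eta^2\lesssim\sum_{\pi\in P}|\wh g(\xi+\pi)|^2$ for $\xi\in\Delta$. Summing gives $\eta^2|\Delta|\lesssim\|g\|_2^2\lesssim p^m$.

The function $F(t)=\E_xg(x+t)\overline{g(x)}$ has Fourier transform $|\wh g|^2$, and
$$|F(t)|\leq\E_x\big(f(x)a(x+t)+a(x)f(x+t)\big).$$
So $\langle|F|,\omega\rangle\lesssim1$ for every density $\omega$, by \eqref{eq:spread}. For all weights $v,v'$, it follows that
$$\sum_\zeta|\wh g(\zeta)|^2\sum_xv(x)v'(x+\zeta)=\langle F\check v,\check v'\rangle\lesssim1.$$
Apply this to $v\star v_0$ and $v'\star v_0$, where $v_0$ is a weight for $P$. By \eqref{eq:star} and separation, we get $\eta^2\sum_{\xi\in\Delta}\sum_xv(x)v'(x+\xi)\lesssim1$. That is, $\|\eta^21_\Delta*v\|_2\lesssim1$ for every weight $v$.

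Now let $v_1$ be a weight for the tame set containing $S_j-c$, and let $v=\sqrt{\Pr(c=\cdot)}\star v_1$. For every possible outcome, $\sum_xv_1(x)v(x+S_j)\gtrsim\sqrt{\Pr(c)}$. The sum of the left side over $\Delta^j$ is $\langle1_\Delta^{*j}*v_1,v\rangle\lesssim\eta^{-2j}$. Jensen's inequality finishes the proof.
\end{proof}

A \emph{bridge} is an exchangeable sequence in $\Delta$, of length tending to infinity, such that for every constant $j$, the sum $S_j$ has a $(P+P)$-rounding $c_j$ with $H(c_j)\leq2h(j)+2m+o(1)$. The next proof starts from the familiar fact that large spectra have many additive relations \cite{S}.

\begin{lemma}\label{lem:bridge}
Every $\eta$-system satisfies $\eta^3|\Delta|\lesssim1$. Every symmetric critical system contains a bridge.
\end{lemma}

\begin{proof}
As $f$ is real, we may replace $\Delta$ by $\Delta\cup-\Delta$. Choose a real $g=\sum_\Delta c_\xi e_\xi$ with $|c_\xi|=1$ and $\langle f,g\rangle\gtrsim\eta|\Delta|$. For an even constant $N$, H\"older's inequality gives
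$$(\eta|\Delta|)^N\lesssim p^m\langle|\psi|^2,g^N\rangle\leq p^m\,\#\{(\xi_1,\dots,\xi_N)\in\Delta^N:S_N\in P+P\}.$$
For a uniformly random such tuple, $h(N)\geq N\log(\eta^3|\Delta|)-m-o(1)$. Lemma \ref{lem:walk} with $c=0$ gives $h(N)\leq o(1)$. As $N$ is arbitrary, the first assertion follows.

In the critical case, $h(N)\geq-m-o(1)$. Apply Lemma \ref{lem:round} to $S_j$ and $S_j-S_N$. We get a $(P+P)$-rounding with $H(c_j)\leq h(j)+h(N-j)-h(N)+o(1)$. Lemma \ref{lem:walk}, applied to the last $N-j$ terms and $-c_j$, gives $h(N-j)\leq H(c_j)/2+o(1)$. Hence $H(c_j)\leq2h(j)+2m+o(1)$. Let $N\to\infty$ by (D).
\end{proof}

Frequencies at tame distance from each other can be merged by shrinking the window.

\begin{lemma}\label{lem:merge}
Suppose that an $\eta$-system $\Delta$ is partitioned into classes of size at least $b$, each inside a translate of one tame set, and that $\eta^2b\geq p^{-O(1)}$. Then some window has an $\eta'$-system $\Delta'$ with $\eta'\gtrsim\eta\sqrt b$ and $\eta'^2|\Delta'|\gtrsim\eta^2|\Delta|$.
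\end{lemma}

\begin{proof}
Consider all dense subsets of $\Delta$ which can be partitioned into classes of a common size $b$, each inside a translate of some tame set $P'$. By (D), we may pass to one that maximizes the limit of $\log(\eta^2b)$.

Let $F=\E_C|\E_{\xi\in C}e_\xi|^2$, where $C$ is a random class. If $v$ is a weight for $P'-P'$, then $\langle F,|\check v|^2*|\check v|^2\rangle\gtrsim1$. So by Corollary \ref{cor:window}, there is a window $\psi'$ such that $\omega=|\psi'|^2$ satisfies $\langle F,\omega\rangle\gtrsim1$. Let $P''\ni0$ be a symmetric tame set containing its spectrum. A dense set of classes $C$ have a \emph{centre} $\zeta\in C$ with $\sum_{\xi\in C}|\wh\omega(\xi-\zeta)|\gtrsim b$. Apply Lemma \ref{lem:group}(i) to the centres and $P+P''$. The group size is $\lesssim1$, as otherwise merging the classes in each group would contradict maximality. Hence a dense set $X$ of centres is $(P+P'')$-separated.

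For $t\in G$, let $\psi_t(x)=\psi(x)\psi'(x-t)$, let $N_t=\|\psi_t\|_2^2$, and let $V_t$ be the Fourier transform of $a|\psi_t|^2$. Then $\E N_t=1$ and $\E_tV_t(\zeta)\overline{e_{\xi-\zeta}(t)}=\wh f(\xi)\wh\omega(\zeta-\xi)$. So for $\zeta\in X$, a suitable $g=\sum_{\xi\in C}c_\xi e_{\xi-\zeta}$ with $|c_\xi|=1$ satisfies $\E_t|V_t(\zeta)g(t)|\gtrsim\eta b$. By \eqref{eq:orth}, we have $\E_tN_t|g(t)|^2\lesssim b$. Therefore
$$\E_tN_t|V_t(\zeta)/N_t|^2\gtrsim\eta^2b.$$
Summing over $X$, we find $t$ with $\sum_{\zeta\in X}|V_t(\zeta)/N_t|^2\gtrsim\eta^2b|X|\approx\eta^2|\Delta|$. Discard the terms well below average and take a dyadic level. This is the required system, with window $\psi_t/\sqrt{N_t}$.
\end{proof}

Consequently, for disjoint subsets $C$ of an $\eta$-system, each inside a translate of one tame set,
\begin{equation}\label{eq:cells}
\sum_C(\eta^2|C|)^{3/2}\lesssim1.
\end{equation}
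Indeed, those with $\eta^2|C|\leq p^{-2m}$ contribute $\lesssim1$ by Lemma \ref{lem:walk}. For the others, apply Lemmas \ref{lem:merge} and \ref{lem:bridge} to each dyadic range of sizes. Now let $\xi\in\Delta$ be random, and suppose that $\xi-Y$ lies in a tame set. Apply \eqref{eq:cells} to the fibres of the rounding from Lemma \ref{lem:round}. By Jensen's inequality,
\begin{equation}\label{eq:cellent}
H(\xi)+\tfrac12H(\xi\mid Y)\leq3y+o(1).
\end{equation}

\subsection{Clusters}

A \emph{cluster} is a tame $\eta$-system of size $\approx\eta^{-2}$. By \eqref{eq:cells}, a tame system cannot be larger. We first show that a family of clusters has many additive relations. For clusters $(\Delta_i)_{i\in I}$ with the same $\eta$, $\psi$ and $P$, let $R(i_1,\dots,i_l)$ be the largest number of tuples in $\Delta_{i_1}\times\dots\times\Delta_{i_l}$ for which a fixed signed sum $\sum\pm\xi_j$ lies in a fixed translate of $P$.

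\begin{lemma}\label{lem:relations}
Let $k$ and $c>0$ be constants. If $R\leq B$ on all but a proportion $O(p^{-c})$ of $I^k$, then $R\geq p^{-m-1}\eta^{-2k}$ on a proportion $\gtrsim p^{-m}/B$ of $I^{2k}$.
\end{lemma}

\begin{proof}
Choose $g_i=\eta\sum_{\Delta_i}c_\xi e_\xi$ with $|c_\xi|=1$ and $\langle f,g_i\rangle\gtrsim1$. By Lemma \ref{lem:tame}(ii) and \eqref{eq:orth}, $\langle f,|g_i|^2\rangle\lesssim1$. Let $g=\E_ig_i$ and $M=\E_i|g_i|^2$. For a suitable $\rho\approx1$, the set $X=\{|g|\geq\rho,\ M\leq\rho^{-2}\}$ satisfies $\E f1_X|g|\gtrsim1$. Put $\sigma=f1_X(g/|g|)^k$, and $g_{\mathbf i}=g_{i_1}\cdots g_{i_k}$ for $\mathbf i\in I^k$. Then
$$\E_{\mathbf i}\langle\sigma,g_{\mathbf i}\rangle=\E f1_X|g|^k\gtrsim1,\qquad\E_{\mathbf i}|\langle\sigma,g_{\mathbf i}\rangle|^2\lesssim\E f1_XM^k\lesssim1.$$
So the first estimate survives if we average only over the tuples with $R(\mathbf i)\leq B$. As $|\sigma|\leq a|\psi|^2$ and $\|a\psi\|_2^2\lesssim p^m$, Cauchy--Schwarz gives
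$$\E_{\mathbf i,\mathbf i'}|\langle\psi g_{\mathbf i},\psi g_{\mathbf i'}\rangle|\gtrsim p^{-m}$$
for pairs of such tuples. Each term is at most $\eta^{2k}R(\mathbf i,\mathbf i')$, by expanding in characters and using Schur's test. Each term is also $\lesssim B$, since $\|\psi g_{\mathbf i}\|_2^2\lesssim R(\mathbf i)$ as in \eqref{eq:orth}. The lemma follows.
\end{proof}

For the rest of this section, $\Delta$ is a symmetric critical system. Thus $\log|\Delta|=3y+o(1)$ and $y\leq m+o(1)$. Our next aim is to split most of $\Delta$ into clusters.

For a random $S$, let $s(S)$ be the infimum of the limiting entropies of its $P'$-roundings, over all tame $P'$. By (D), it is attained by some rounding $[S]$. If $S-Y$ lies in a tame set, then Lemma \ref{lem:round} applied to $[S]$ and $Y$ gives $I([S];Y)\geq s(S)-o(1)$. Hence
\begin{equation}\label{eq:class}
H([S]\mid Y)=o(1).
\end{equation}
The same lemma shows that $s_j=s(S_j)$ is subadditive for an exchangeable sequence.

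\begin{lemma}\label{lem:flat}
Let $\xi_1,\xi_2,\dots\in\Delta$ be exchangeable, with $h(j)=\theta j+o(1)$ for every constant $j$, and suppose that $\lim_js_j/j\leq2\theta$. Then $\theta=0$, and $\xi_1$ lies in a tame set with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Let $\sigma=\lim s_j/j\geq0$, and fix constants $k$ and $\delta>0$. Choose $t$ with $s_t\leq(\sigma+\delta/k)t$. Choose $N=tM$ with $M>kt$ such that $s_N\leq(\sigma+\delta)N$ and $s_N-s_{N-t}\geq(\sigma-\delta/k)t$. For a set $B$ of $t$ indices in $[N]$, let $S_B=\sum_{j\in B}\xi_j$. By \eqref{eq:class},
$$H([S_B]\mid[S_N])\leq s_t+s_{N-t}-s_N+o(1)\leq2\delta t/k+o(1).$$
Identify $[N]$ with $[t]\times\mathbb Z_M$, and consider the $kM$ lines $\{(x,z+lx):x\in[t]\}$, where $z\in\mathbb Z_M$ and $l\in[k]$. Every point is on $k$ lines, and two lines share at most one point. The joint entropy of $[S_B]$ over all lines $B$ is at most $(\sigma+3\delta)N+o(1)$.

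The $\xi_j$ are independent up to entropy $o(1)$. So some term $\xi$, lying on lines $B_1,\dots,B_k$, satisfies
$$I(\xi;Y)\leq\sigma+3\delta+o(1),\qquad\text{where }Y=([S_{B_1}],\dots,[S_{B_k}]).$$
Put $U_l=S_{B_l}-\xi$. Let $(\xi',U'_1,\dots,U_k')$ be a conditionally independent copy of $(\xi,U_1,\dots,U_k)$ given $Y$, and let $\zeta=\xi-\xi'$. The $U_l$ involve disjoint sets of terms, so $\sum_lI(\zeta;U_l)\leq H(\zeta)+o(1)\leq6m+o(1)$. The same holds for the $U_l'$. Hence some pair $(U,U')=(U_l,U_l')$ has $I(\zeta;U)+I(\zeta;U')\leq12m/k+o(1)$.

The variable $U'-U-\zeta$ lies in a tame set, with a weight $v_0$, say. Let $v=\sqrt{\Pr(U=\cdot)}\star v_0$. By Cauchy--Schwarz, as in \eqref{eq:star},
\begin{align*}
C_v(\zeta)&\gtrsim\sum_{U,U'}\sqrt{\Pr(U)\Pr(U'\mid U,\zeta)}\sqrt{\Pr(U')\Pr(U\mid U',\zeta)}\\
&=\E\Bigg[\sqrt{\frac{\Pr(U)\Pr(U')}{\Pr(U\mid\zeta)\Pr(U'\mid\zeta)}}\ \Bigg|\ \zeta\Bigg].
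\end{align*}
Jensen's inequality gives $\E\log C_v(\zeta)\geq-6m/k-o(1)$.

Now let $k\to\infty$ and $\delta\to0$ by (D). We get a pair with $I(\xi;\xi')\leq2\theta+o(1)$ such that $\xi-\xi'$ lies in a tame set with probability $1-o(1)$. Redefining $\xi'=\xi$ on the exceptional event changes the entropies by $o(1)$. As $H(\xi)=2y+\theta+o(1)$, inequality \eqref{eq:cellent} gives $3\theta\leq I(\xi;\xi')+o(1)\leq2\theta+o(1)$. Since $2\theta\geq\sigma\geq0$, we have $\theta=0$. By Lemma \ref{lem:round}, $\xi$ now has a tame rounding of entropy $o(1)$. So with probability $1-o(1)$ it lies in a union of $\lesssim1$ translates of a tame set, which is tame.
\end{proof}

\begin{lemma}\label{lem:clusters}
For every constant $\delta>0$ there is a constant $r(\delta)$ such that the following holds for all constants $\delta_1,\delta_2>0$. Let $r_l=r(\delta_l)$ and $r=\max(r_1,r_2)$. Then $\Delta$ contains $\approx1/\eta$ disjoint clusters, each carrying an exchangeable sequence $\xi_1,\dots,\xi_r$ of entropy $2yr-o(1)$, such that for $l=1,2$, the sum $S_{r_l}$ lies in a union of $p^{\delta_lr_l/12}$ translates of $P+P$ with probability at least $0.9$.
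\end{lemma}

\begin{proof}
Take any bridge in $\Delta$, and identify $h(j)$ with its limit. This function is concave and at least $-m$, so its increments tend to some $\theta\geq0$. Let $Z$ consist of the first $u$ terms, where $u\to\infty$ slowly, and renumber the remaining terms from $1$. Then $H(\xi_1,\dots,\xi_j\mid Z)=(2y+\theta)j+o(1)$ for every constant $j$.

Let $h_z$ be the function $h$ conditioned on $Z=z$. The quantity $jh_z(1)-h_z(j)$ is nonnegative and has mean $o(1)$. The quantity $H(c_j\mid Z=z)-2h_z(j)$ is at least $-o(1)$ by Lemma \ref{lem:walk}. Its mean is at most $2h(j)-2\theta j+2m+o(1)$, which is sublinear in $j$. Apply Markov's inequality to the first quantity, and to the second along a sparse sequence of values of $j$. For every constant $\beta>0$, we get a set of \emph{good} values $z$, of probability at least $1-\beta$, for which the conditioned sequence satisfies the hypotheses of Lemma \ref{lem:flat}. Good values have $h_z(1)=o(1)$, and always $h_z(1)\leq m+o(1)$. Therefore $\theta=0$.

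It follows that for every $\delta$ there is $r=r(\delta)$ such that \emph{every} bridge in $\Delta$ has $2h(r)+2m\leq\delta r/1000$. Otherwise, concavity and (D) would give a bridge with $\theta>0$.

Let $\Delta'\subset\Delta$ be symmetric with $|\Delta'|\geq|\Delta|/2$, and take a bridge in $\Delta'$. By Markov's inequality, some good $z$ has $H(c_{r_l}\mid Z=z)\leq\delta_lr_l/200$ for $l=1,2$. Given $Z=z$, the values of $c_{r_l}$ of probability at least $p^{-\delta_lr_l/12}$ then have total probability at least $0.94$. By Lemma \ref{lem:flat}, $\xi_1$ lies in a tame subset of $\Delta'$ with probability $1-o(1)$. This subset is a cluster, as $\xi_1$ has entropy $2y+o(1)$. Condition on the first $r$ terms lying in it. Finally, remove the cluster and its negative, and repeat until half of $\Delta$ is gone. The estimates are uniform by (U).
\end{proof}

\subsection{The critical case}

\begin{proof}[Proof of Theorem \ref{thm:spectrum}]
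By Lemma \ref{lem:bridge}, it remains to rule out a symmetric critical system with $y_0=\lim y>0$. Put $\delta'=\delta/(5r(\delta))$ for any $\delta$, and choose
$$\delta_1=y_0/4,\qquad\delta_2=\delta_1'/8.$$
Let $(\Delta_i)_{i\in I}$ be the clusters of Lemma \ref{lem:clusters}, and let $k$ be a large constant. A \emph{transversal} is a set $P\pm\Delta_{i_1}\pm\dots\pm\Delta_{i_l}$ with $l\leq2k$. Transversals are tame.

Let $\delta$ be $\delta_1$ or $\delta_2$, let $r=r(\delta)$, and run the following process. Suppose that for some transversal $T$, at least $p^{-\delta'}|I|$ clusters have $\lceil p^\delta\rceil$ remaining elements in a translate of $T$. Then remove such a set of elements, called a \emph{cell}, from each of these clusters. This is one round, and we repeat it as long as possible. Choose $i\in I$ uniformly, and then the sequence $\xi_1,\dots,\xi_r$ carried by $\Delta_i$.

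\begin{claim}
The probability that $\xi_1$ is removed is at most $1/3$.
\end{claim}

\begin{proof}
Suppose not, and let $r'=\lceil r/6\rceil$. With probability at least $1/5$, at least $r'$ terms are removed. So with probability at least $2^{-r}/10$, the terms $\xi_1,\dots,\xi_{r'}$ are removed and $S_r$ lies in one of the $p^{\delta r/12}$ translates of $P+P$. Condition on this event, and let $c$ name the translate. The entropy of $(i,\xi_1,\dots,\xi_r)$ is still maximal up to $o(1)$.

For $j\leq r'$, let $\ell_j$ be the round in which $\xi_j$ is removed. Counting cells and rounds, we have, up to $o(1)$,
$$H(\ell_j\mid i)\leq2y-\delta,\qquad H(\ell_j)\leq2y-\delta+\delta',\qquad H(\xi_j\mid i,\ell_j)\leq\delta.$$
The first bound gives
$$H(\xi_1,\dots,\xi_{r'}\mid i,\ell_1,\dots,\ell_{r'},c,\xi_{>r'})\geq\delta r'-\delta r/12-o(1)\geq\delta r'/2-o(1).$$
So some $j\leq r'$ has $H(\xi_j\mid Y)\geq\delta/2-o(1)$, where $Y=(i,\ell_1,\dots,\ell_{r'},c,\xi_{>j})$. The other two bounds give $H(i\mid\ell_{<j})\geq y-r\delta'-o(1)$. The clusters are disjoint and $H(\xi_j\mid i,\xi_{<j})=2y-o(1)$, so $H(\xi_j\mid\ell_{<j})\geq3y-r\delta'-o(1)$.

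Now $Y$ determines the cells of $\xi_1,\dots,\xi_{j-1}$. Hence it determines $\xi_j$ up to a tame set depending only on $\ell_{<j}$, namely $P+P$ minus the transversals of these rounds. Apply \eqref{eq:cellent} for each value of $\ell_{<j}$ and average. We get $\delta/4\leq r\delta'=\delta/5$, a contradiction.
\end{proof}

Run the two processes separately, and keep the elements removed by neither. Then $\xi_1$ is kept with probability at least $1/3$, and so it is kept with conditional probability at least $1/6$ for at least $|I|/6$ indices. As $\xi_1$ has almost maximal entropy, the kept parts of these clusters have size $\approx\eta^{-2}$. We apply Lemma \ref{lem:relations} to these smaller clusters.

Choose $i_1,i_2,\dots$ at random. Call step $j$ \emph{$\delta$-bad} if the $j$-th smaller cluster has at least $p^\delta$ elements in a translate of some $P\pm\Delta_{i_1}\pm\dots\pm\Delta_{i_{j-1}}$. For $\delta\in\{\delta_1,\delta_2\}$, this has probability $O(p^{-\delta'})$ given the earlier steps. Choosing the summands from last to first, we see that a tuple of length $l\leq2k$ with $b$ bad steps has $R\lesssim p^{\delta l}\eta^{-2b}$.

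Therefore, $R\lesssim p^{\delta_2k}$ on all but a proportion $O(p^{-\delta_2'})$ of the $k$-tuples. By Lemma \ref{lem:relations}, a proportion $\gtrsim p^{-m-\delta_1'k/8}$ of the $2k$-tuples have $R\gtrsim p^{2y_0k-m-1}$. On the other hand, all but a proportion $O(p^{-\delta_1'k/4})$ of them have at most $k/4$ steps that are $\delta_1$-bad, and so have $R\lesssim p^{y_0k}$. For large $k$, this is a contradiction.
\end{proof}

\section{Counting collinear triples}\label{sect:count}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\psi$ and $P$ be given by Lemma \ref{lem:setup}, and let $f=a|\psi|^2$, so that $\wh f(0)\gtrsim1$. By Corollary \ref{cor:generic}, we may assume that every $\lambda\in\Lambda$ is generic. Fix such a $\lambda$, and let $(c_1,c_2,c_3)=(1,\lambda,-1-\lambda)$. As \eqref{eq:main} has only trivial solutions in $A$,
$$\sum_\xi\wh f(c_1\xi)\wh f(c_2\xi)\wh f(c_3\xi)\leq\|f\|_\infty^3/|G|,$$
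which is smaller than any moderate power of $1/p$. The terms with a factor below $p^{-K}$ contribute at most $3p^{-K}\|f\|_2^2$. By dyadic pigeonholing, there are $\eta_1,\eta_2,\eta_3\geq p^{-O_\eps(1)}$ and a set $\Xi$ of nonzero frequencies such that
\begin{equation}\label{eq:mass}
|\wh f(c_j\xi)|\geq\eta_j\ \text{ on }\Xi,\qquad|\Xi|\eta_1\eta_2\eta_3\gtrsim1.
\end{equation}

\begin{claim}\label{claim:cluster}
For $j=1,2$, there is a cluster with parameter $\eta_j$ and window $\psi$ inside a translate of $r(\lambda)\Sigma+r'(\lambda)\Sigma$, where $(r,r')$ is the $j$-th choice in the definition of generic tuples.
\end{claim}

\begin{proof}
Apply Lemma \ref{lem:group}(i) to $\Xi$ and $c_j^{-1}P$ for $j=1,2,3$ in turn, each time passing to the dense subset. Let $b_j$ be the size of the $j$-groups. Join two points in colour $j$ if they are in the same $j$-group and their difference is in $c_j^{-1}\Sigma$. Repeatedly delete a point with fewer than $\rho b_j$ neighbours in some colour $j$. By \eqref{eq:pairs}, each $j$-group loses $\lesssim\rho b_j$ points on account of colour $j$. So for a suitable $\rho\approx1$, a dense set $\Xi'$ survives.

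Let $\{j,k,l\}=\{1,2,3\}$. For $\xi\in\Xi'$, let $B_j(\xi)$ be the set of endpoints of the walks in $\Xi'$ which start at $\xi$ and take a step of colour $k$ followed by one of colour $l$. As $\lambda$ is generic, $|B_j(\xi)|\gtrsim b_kb_l$ and $c_jB_j(\xi)$ is $P$-separated. In particular, $B_j(\xi)$ meets $\gtrsim b_kb_l$ of the $j$-groups.

Take the representatives of the $j$-groups that meet $\Xi'$, and multiply them by $c_j$. They form an $\eta_j$-system $\Delta_j$ of size $\approx|\Xi|/b_j$. For a symmetric tame set $P'$, every element of $\Delta_j$ has $\gtrsim b_kb_l$ elements of $\Delta_j$ in its translate of $P'$. A maximal disjoint family of such translates yields a partition of $\Delta_j$ into classes of size $\gtrsim b_kb_l$, each inside a translate of $P'+P'$. By \eqref{eq:cells},
$$\eta_j^3\,\frac{|\Xi|}{b_j}\sqrt{b_kb_l}\lesssim1.$$
The product of the three left sides is $(|\Xi|\eta_1\eta_2\eta_3)^3\gtrsim1$. So each of them is $\approx1$, and the system which Lemma \ref{lem:merge} produces from $\Delta_j$ is critical. By Theorem \ref{thm:spectrum}, its parameter is $\approx1$. Hence $\eta_j^2|\Delta_j|\lesssim1$, and therefore $b_kb_l\gtrsim\eta_j^{-2}$. A subset of $c_jB_j(\xi)$ is the required cluster.
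\end{proof}

Now let $\lambda$ vary, and pass to a dense set $I\subset\Lambda$ on which the dyadic values $\eta_1,\eta_2$ are the same. We claim that $\eta_1\approx\eta_2\approx1$. Suppose instead that $\eta_j\leq p^{-c}$ for a constant $c>0$, and consider the clusters of Claim \ref{claim:cluster}, indexed by $\lambda\in I$. A tuple which becomes generic after $u$ deletions has $R\lesssim\eta_j^{-2u}$. Choose constants $u>4m/\gamma$ and $k>u+(m+2)/c$. By Corollary \ref{cor:generic}, we have $R\lesssim1$ on all but a proportion $O(|I|^{-1/2})$ of $I^k$, and $R\lesssim\eta_j^{-2u}$ on all but a proportion $\lesssim p^{-2m}$ of $I^{2k}$. This contradicts Lemma \ref{lem:relations}.

Thus by \eqref{eq:mass}, for every $\lambda\in I$ there is $\xi_\lambda\neq0$ with $|\wh f(\xi_\lambda)|\gtrsim1$ and $|\wh f(\lambda\xi_\lambda)|\gtrsim1$. Apply Lemma \ref{lem:group}(i) to the family $(\xi_\lambda)$ and $P$. The representatives form a $1$-system, so there are $\lesssim1$ groups by Theorem \ref{thm:spectrum}. Hence $\xi_\lambda$ lies in a single translate of $P$ for a dense set of $\lambda$. Repeating this for $\lambda\xi_\lambda$, we find $w_0\in\wh G^2$ such that
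$$0\neq(\xi_\lambda,\lambda\xi_\lambda)\in w_0+P\times P$$
for all $\lambda$ in a dense subset of $\Lambda$. A uniformly random element of this subset is unpredictable. This contradicts Lemma \ref{lem:generic} with $(r_1,r_2)=(t,-1)$, and completes the proof.
\end{proof}

\end{document}
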